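\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Quantitative rigidity of differential inclusions\\ into arbitrary closed sets in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all closed sets $K\subset\R^{2\times2}$ which satisfy the rigidity estimate
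\[
\inf_{A\in K}\int_\Omega|Du-A|^p\,dx\le C\int_\Omega\dist^p(Du,K)\,dx,\qquad\forall u\in W^{1,p}(\Omega;\R^2),
\]
for some $p\in(1,\infty)$. They are the sets which are uniformly free of rank-one connections and of $\mathcal T_4$ configurations, and whose Assouad dimension is less than $2$. No regularity, boundedness or connectedness is assumed. The admissible exponents form a half-line $(p_K,\infty)$. If $K$ is elliptic with constant $k<1$, then $p_K\le 1+k$, so the $L^2$ estimate holds, and a curve with one corner attains this bound. For non-elliptic sets $p_K$ can be arbitrarily large. The proof combines a blow-up criterion, valid in all dimensions, with a separation argument for quasiregular maps which is iterated over all scales of $K$.
\end{abstract}

\section{Introduction}

By a classical theorem going back to Liouville, a map whose gradient takes all its values in $SO(n)$ is affine. Friesecke, James and M\"uller \cite{FJM02} found the optimal quantitative form of this fact. For $K=SO(n)$, $p=2$ and any bounded Lipschitz domain $\Omega$, they proved that
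\begin{equation}\label{eq:global}
\inf_{A\in K}\|Du-A\|_{L^p(\Omega)}\le C\|\dist(Du,K)\|_{L^p(\Omega)}\qquad\forall u\in W^{1,p}(\Omega).
\end{equation}
Given $1<p<\infty$, we call a nonempty closed set $K\subset\R^{m\times n}$ \emph{$p$-rigid} if it satisfies the interior version of this inequality,
\begin{equation}\label{eq:interior}
\inf_{A\in K}\int_{B_{1/2}}|Du-A|^p\,dx\le C\int_{B_1}\dist^p(Du,K)\,dx\qquad\forall u\in W^{1,p}(B_1;\R^m).
\end{equation}

Such estimates were obtained for two incompatible wells in \cite{CM04,DS06}. Lamy, Lorent and Peng \cite{LLP24} proved that every smooth closed elliptic curve in $\R^{2\times2}$ is $2$-rigid. Borken \cite{B26} then characterized the $p$-rigid compact $C^1$-submanifolds with boundary of $\R^{m\times n}$: bounded approximate solutions must converge to affine maps, and the inclusions into the tangent spaces must have only affine solutions. These conditions do not depend on $p$. He also showed that the estimate for such a manifold survives small bi-Lipschitz perturbations. Corica and Spadaro \cite{CS26} obtained a constant for $SO(2)\cup\mu SO(2)$ which stays bounded as the wells merge.

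All these results concern manifolds or small perturbations of them. The qualitative theory in the plane reaches much further. Faraco and Sz\'ekelyhidi \cite{FS08} proved that equi-Lipschitz approximate solutions have precompact gradients whenever $K\subset\R^{2\times2}$ is compact and contains neither rank-one connections nor $\mathcal T_4$ configurations.

Our main result is a quantitative theorem at this level of generality. It involves the following conditions on $K\subset\R^{2\times2}$, in which $c\in(0,1/2]$ is a constant, $X_1,\dots,X_4$ are arbitrary distinct points of $K$, and $d_{ij}=\det(X_i-X_j)$.
\begin{itemize}
\item[(R)] $|\det(X-Y)|\ge c|X-Y|^2$ for all $X,Y\in K$.
\item[(T1)] It never happens that $d_{12},d_{23},d_{34}$ have one sign and $d_{13},d_{14},d_{24}$ have the other.
\item[(T2)] If $d_{12},d_{34}$ have one sign and $d_{13},d_{14},d_{23},d_{24}$ have the other, then
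\[
\sqrt{d_{12}d_{34}}\le(1-c)\big(\sqrt{d_{13}d_{24}}+\sqrt{d_{14}d_{23}}\big).
\]
\item[(P)] The set of first columns $Ke_1\subset\R^2$ is porous: every disc, of any radius $r$, contains an open disc of radius $cr$ which does not meet $Ke_1$.
\end{itemize}
Condition (R) excludes rank-one connections uniformly at all scales. Conditions (T1) and (T2) do the same for $\mathcal T_4$ configurations, whose classification by signs is due to Sz\'ekelyhidi \cite{S05}. Under (R), the map $X\mapsto Xe_1$ is bi-Lipschitz on $K$, so (P) holds for some $c$ exactly when $K$ has Assouad dimension less than $2$ \cite{L98}.

\begin{theorem}\label{t:main}
A nonempty closed set $K\subset\R^{2\times2}$ is $p$-rigid for some $p\in(1,\infty)$ if and only if it satisfies {\rm(R), (T1), (T2)} and {\rm(P)} for some $c>0$. In that case there is $p_K\in[1,\infty)$, bounded in terms of $c$, such that $K$ is $p$-rigid precisely when $p>p_K$.
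\end{theorem}

Write $X^+,X^-\in\C$ for the conformal and anticonformal parts of $X$. For $0\le k<1$, we say that $K$ is \emph{$k$-elliptic} if $|X^--Y^-|\le k|X^+-Y^+|$ for all $X,Y\in K$. This is the ellipticity condition $|X-Y|^2\le C_*\det(X-Y)$ of \cite{LLP24}, with $k^2=(C_*-2)/(C_*+2)$. For these sets we obtain the sharp range of exponents, and it contains $p=2$.

\begin{theorem}\label{t:ell}
Let $K\subset\R^{2\times2}$ be nonempty and closed.
\begin{itemize}
\item[(i)] If $K$ is $k$-elliptic and satisfies {\rm(P)}, then \eqref{eq:global} holds for every $p>1+k$ and every bounded Lipschitz domain $\Omega$, with $C=C(k,c,p,\Omega)$.
\item[(ii)] If $K$ is connected, then it is $2$-rigid if and only if it satisfies {\rm(R)} and {\rm(P)} for some $c>0$.
\end{itemize}
\end{theorem}

For instance, (i) applies to elliptic Lipschitz curves, quasicircles and self-similar Cantor sets of dimension less than $2$. By \cite{DGT23}, it also yields a unique continuation principle for each of these sets.

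\begin{remark}\label{r:global}
The estimate \eqref{eq:interior}, or \eqref{eq:global} on a cube, implies \eqref{eq:global} on every bounded Lipschitz domain. This is the covering argument of \cite[proof of Theorem~3.1]{FJM02}, see also \cite{B26}, and it uses no property of $K$. One glues the local constant matrices on a Whitney cover into a field $G$ satisfying
\[
\|Du-G\|_{L^p}+\|\dist(\cdot,\partial\Omega)DG\|_{L^p}\le C\|\dist(Du,K)\|_{L^p},
\]
and applies the weighted Poincar\'e inequality to $G$. Moreover, by the triangle inequality, the left-hand side of \eqref{eq:global} may be replaced by $\|Du-(Du)_\Omega\|_{L^p}$, where $(Du)_\Omega$ is the mean value.
\end{remark}

The two theorems are sharp in the following respects.
\begin{itemize}
\item Porosity is not a consequence of qualitative rigidity. The conformal matrices with $\operatorname{Re}X^+,\operatorname{Im}X^+\in\{0,1,\frac12,\frac13,\dots\}$ form a countable compact set. It is qualitatively rigid by Lemma~\ref{l:ell}, but it fails (P), so it is $p$-rigid for no $p$.
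\item For each $k\in(0,1)$ there is a $k$-elliptic curve, made of two segments, with $p_K=1+k$. So the independence of $p$ found in \cite{B26} is lost as soon as $K$ has a corner.
\item In Theorem~\ref{t:main} one cannot take $p=2$, or any other fixed exponent. There are compact sets for which $p_K$ is finite and arbitrarily large.
\end{itemize}
We have no closed formula for $p_K$ in general. For a prescribed $p$, the necessary and sufficient condition is the qualitative one in Proposition~\ref{p:tangent} below.

The proofs in \cite{FJM02,LLP24,B26} linearize $K$, which is impossible here. We use all the blow-ups of $K$ in place of its tangent spaces. Nonempty closed sets $K_j$ \emph{converge} to $K'$ if $\dist(\cdot,K_j)\to\dist(\cdot,K')$ locally uniformly. A convergent subsequence exists as soon as $\dist(0,K_j)$ is bounded. A \emph{weak tangent} of $K$ is any limit of sets $t_j(K-A_j)$, with $t_j>0$ and $A_j\in\R^{m\times n}$.

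Let $Q=(0,1)^n$. We call $K$ \emph{sequentially $p$-rigid} if
\[
\left.\begin{array}{l}(Du_j)\text{ is bounded in }L^{p,\infty}(Q)\\ \dist(Du_j,K)\to0\text{ in measure}\end{array}\right\}
\quad\Longrightarrow\quad\|Du_j-(Du_j)_Q\|_{L^1(Q)}\to0 .
\]
Here $L^{p,\infty}$ is weak $L^p$, with $\|f\|_{L^{p,\infty}}=\sup_t t\,|\{|f|>t\}|^{1/p}$.

\begin{proposition}\label{p:tangent}
Let $1<p<\infty$, and let $\mathcal F$ be a family of nonempty closed subsets of $\R^{m\times n}$ which is stable under translations, dilations and limits. All members of $\mathcal F$ are $p$-rigid if and only if they are all sequentially $p$-rigid. In that case there is $s<p$ such that, for each $q>s$, they are all $q$-rigid with a common constant.

In particular, a closed set is $p$-rigid if and only if all its weak tangents are sequentially $p$-rigid, and the set of such $p$ is empty or an open half-line.
\end{proposition}

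This extends the criterion of \cite{B26} to arbitrary closed sets. As in that paper, an inequality of John and Nirenberg plays a central role.

Weak tangents are usually unbounded, so the compactness theorem of \cite{FS08} does not apply to them. Indeed, it fails for unbounded sets in any fixed $L^p$, see Section~\ref{s:ex}. The main ingredient of Theorem~\ref{t:main} is an incompatibility statement which allows unbounded sets and is uniform in the sets. Put $c_1=c^2/2$. A \emph{splitting} is a pair $(M,N)$ of nonempty closed sets such that $M\cup N$ satisfies (R), (T1) and (T2), the sign of $\det(X-Y)$ is the same for all $X\in M$ and $Y\in N$, and
\[
\dist(M,N)>0,\qquad\dist(M,N)\ge c_1\diam M .
\]

\begin{proposition}\label{p:split}
Let $(M_j,N_j)$ be splittings with the same constant $c$, with $0\in M_j$ and $\dist(M_j,N_j)=1$. Let $(u_j)$ be bounded in $H^1(B_1;\R^2)$, with $\dist(Du_j,M_j\cup N_j)\to0$ in $L^2(B_1)$. Then, along a subsequence, either $\dist(Du_j,M_j)\to0$ or $\dist(Du_j,N_j)\to0$ in $L^2_\loc(B_1)$.
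\end{proposition}

Its proof builds on three known ideas: the separating curves of \cite{S05}, the correction of approximate solutions by a Beltrami equation in \cite{FS08}, and the stability of the branch set in \cite{KS08}. We give all the arguments, because we need them for unbounded sets. To deduce Theorem~\ref{t:main}, we peel $K$ by successive splittings. Each one costs a fixed factor, and only $O(\log R)$ of them are needed to descend from scale $R$. For large $p$, the decay of the tails of $Du_j$ beats this polynomial loss.

Section~\ref{s:basic} contains the necessity of the four conditions and two further lemmas. Propositions~\ref{p:tangent} and~\ref{p:split} are proved in Sections~\ref{s:tangent} and~\ref{s:split}, and the theorems in Section~\ref{s:proof}. The examples are constructed in Section~\ref{s:ex}.

\section{Basic ingredients: necessary conditions, elliptic sets and sign graphs}\label{s:basic}

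For a set $S$ satisfying (R), the \emph{positive graph} on $S$ joins $X$ and $Y$ when $\det(X-Y)>0$. The \emph{negative graph} is its complement. We denote by $S^\pm(A)$ the connected components of a point $A$ in these two graphs. This section is devoted to the following three lemmas.

\begin{lemma}\label{l:nec}
If $K\subset\R^{2\times2}$ is $p$-rigid for some $p$, then it satisfies {\rm(R), (T1), (T2)} and {\rm(P)} for some $c>0$.
\end{lemma}

\begin{lemma}\label{l:ell}
If $K$ is closed and $k$-elliptic, and $Ke_1$ has empty interior, then $K$ is sequentially $p$-rigid for every $p>1+k$.
\end{lemma}

\begin{lemma}\label{l:graph}
Let $S$ be closed and satisfy {\rm(R), (T1)} and {\rm(T2)}. Let $A\in S$, and let $M$ be $S^+(A)$ or $S^-(A)$.
\begin{itemize}
\item[(i)] If $M\ne S$ and $M\neq\{A\}$, then $(M,S\setminus M)$ is a splitting.
\item[(ii)] If the neighbors of $A$ in the graph defining $M$ form a bounded set, then $M$ is bounded.
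\item[(iii)] If $S$ is compact and $S\neq\{A\}$, then $S^+(A)\neq S$ or $S^-(A)\ne S$.
\end{itemize}
\end{lemma}

We first fix notation. Identifying $\R^2$ with $\C$, we write $X=[X^+,X^-]$ when $X\xi=X^+\xi+X^-\bar\xi$. Then
\[
\det X=|X^+|^2-|X^-|^2,\qquad|X|^2=2|X^+|^2+2|X^-|^2,\qquad Du=[\partial u,\bar\partial u].
\]
Multiplying the second row by $-1$ changes the sign of all determinants, and preserves rigidity and the four conditions. We call this a \emph{reflection}.

If (R) holds, then $|(X-Y)e_1|\ge c|X-Y|$ on $K$. Moreover, for $X,Y,Z\in K$,
\begin{equation}\label{eq:sign}
\det(X-Z)\det(Y-Z)<0\quad\Longrightarrow\quad|X-Y|\ge c\big(|X-Z|+|Y-Z|\big).
\end{equation}
Indeed, the difference of the two determinants has modulus at least $c(|X-Z|^2+|Y-Z|^2)$ and at most $\frac12|X-Y|(|X-Z|+|Y-Z|)$.

For compactly supported measures on $\R^{2\times2}$ we set
\[
\la\alpha,\beta\ra=\iint\det(X-Y)\,d\alpha(X)\,d\beta(Y).
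\]
If $\mu$ is a probability measure with barycenter $\bar\mu$, then
\begin{equation}\label{eq:bary}
\int\det(X-P)\,d\mu(X)=\tfrac12\la\mu,\mu\ra+\det(\bar\mu-P)\qquad\forall P\in\R^{2\times2}.
\end{equation}
For the standard facts on laminates and gradient Young measures we refer to \cite{M99}.

A map $f\in H^1_\loc$ is \emph{$\kappa$-quasiregular}, where $0\le\kappa<1$, if $|\bar\partial f|\le\kappa|\partial f|$ a.e. We use the following results, see \cite{AIM09}. The third is due to Astala, Iwaniec and Saksman \cite{AIS01}.
\begin{itemize}
\item[(Q1)] A nonconstant quasiregular map on a domain is continuous, open and discrete, and its local index is positive. It is locally injective outside a discrete set, and its local inverses are quasiregular.
\item[(Q2)] A family of $\kappa$-quasiregular maps which is bounded in $L^2_\loc$ is bounded in $W^{1,2+\e}_\loc$ for some $\e>0$. Hence it is locally equicontinuous, and its limits are $\kappa$-quasiregular.
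\item[(Q3)] Let $\mathcal S$ be the Beurling transform and $1+\kappa<s\le2$. If $\|\mu\|_\infty\le\kappa$, then $I-\mu\mathcal S$ is invertible on $L^s(\C)$, and its inverse has norm at most $C(\kappa,s)$. Every $f\in W^{1,s}_\loc$ with $|\bar\partial f|\le\kappa|\partial f|$ is quasiregular.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{l:nec}]
The rigidity estimate is invariant under translations and dilations of $K$. It passes to limits of sets, first for Lipschitz $u$ and then by density. So all weak tangents of $K$ are $p$-rigid. In particular, every compactly supported homogeneous gradient Young measure on a weak tangent is a Dirac mass, and every smooth exact solution is affine.

\emph{Condition} (R). If it fails for all $c$, there are $X_j\neq Y_j$ in $K$ such that a limit of $(K-Y_j)/|X_j-Y_j|$ contains $0$ and a rank-one matrix. This weak tangent supports a nontrivial laminate.

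\emph{Condition} (P). If it fails for all $c$, there are discs $B_{r_j}(a_j)$ which contain no disc of radius $r_j/j$ disjoint from $Ke_1$. Pick $A_j\in K$ with $|A_je_1-a_j|<r_j/j$. By (R), a limit of $\sqrt j\,r_j^{-1}(K-A_j)$ is the graph of a Lipschitz function over the whole plane of first columns. Blowing up at a point of differentiability, we obtain a weak tangent $\{X:Xe_2=TXe_1\}$ with $T$ linear. It admits the nonaffine solution $u=x_1^2e_1+2x_1x_2Te_1+x_2^2T^2e_1$.

\emph{Conditions} (T1) \emph{and} (T2). We recall the algebraic criterion of \cite{S05}. Suppose that $\tau>1$ and $\lambda_1,\dots,\lambda_4>0$ solve
\begin{equation}\label{eq:T4}
\tau\sum_{j<i}d_{ij}\lambda_j+\sum_{j>i}d_{ij}\lambda_j=0\qquad\text{for }i=1,\dots,4 .
\end{equation}
For $1\le i\le5$ put $\mu_i=\tau\sum_{j<i}\lambda_j\delta_{X_j}+\sum_{j\ge i}\lambda_j\delta_{X_j}$. Then $\la\mu_i,\delta_{X_i}\ra=0$ and $\mu_{i+1}=\mu_i+(\tau-1)\lambda_i\delta_{X_i}$. So $\la\mu_i,\mu_i\ra$ is independent of $i$, and it vanishes because $\mu_5=\tau\mu_1$. By \eqref{eq:bary}, the barycenter $P_i$ of $\mu_i$ satisfies $\det(P_i-X_i)=0$. Also $P_{i+1}\in[P_i,X_i]$ and $P_5=P_1$. Splitting repeatedly along this cycle shows that $\mu_1$, once normalized, is a laminate.

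Write $a_{ij}=|d_{ij}|$. If (T1) fails, we may reflect and relabel so that the negative determinants are $d_{14},d_{24},d_{23}$. Then \eqref{eq:T4} becomes
\begin{align*}
a_{12}\lambda_1&=(a_{23}\lambda_3+a_{24}\lambda_4)/\tau,& a_{23}\lambda_2&=a_{13}\lambda_1+a_{34}\lambda_4/\tau,\\
a_{34}\lambda_3&=a_{14}\lambda_1+a_{24}\lambda_2,& a_{14}\lambda_4&=a_{12}\lambda_2+a_{13}\lambda_3 .
\end{align*}
This has the form $\lambda=L\lambda$, with $L=L(\tau)$ nonnegative and irreducible. At $\tau=1$ we have $(L_{13}L_{31})(L_{24}L_{42})=1$. So some principal $2\times2$ submatrix has spectral radius at least $1$, and $L(1)$ has spectral radius greater than $1$. As $\tau\to\infty$, $L$ tends to a nilpotent matrix. The Perron--Frobenius theorem gives a positive solution for some $\tau>1$, which is a contradiction.

Next consider a quadruple in a weak tangent with $d_{12},d_{34}<0$ and the other four determinants positive. Now \eqref{eq:T4} becomes
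\begin{align*}
a_{12}\lambda_1&=(a_{23}\lambda_3+a_{24}\lambda_4)/\tau,& a_{12}\lambda_2&=a_{13}\lambda_3+a_{14}\lambda_4,\\
a_{34}\lambda_3&=a_{14}\lambda_1+a_{24}\lambda_2,& a_{34}\lambda_4&=\tau(a_{13}\lambda_1+a_{23}\lambda_2).
\end{align*}
After eliminating $\lambda_1$ and $\lambda_2$, we seek a fixed vector of a positive $2\times2$ matrix. Its spectral radius tends to infinity with $\tau$, and at $\tau=1$ it equals $\Theta^2$, where
\[
\Theta=\big(\sqrt{a_{13}a_{24}}+\sqrt{a_{14}a_{23}}\big)/\sqrt{a_{12}a_{34}} .
\]
So $\Theta<1$ yields a nontrivial laminate. If $\Theta=1$, apply this to the points $[\theta X_i^+,X_i^-]$ and let $\theta\uparrow1$. The two equations without $\tau$ show that $\lambda_2$ and $\lambda_3$ stay comparable to $\sum\lambda_i$, so the limit is a nontrivial gradient Young measure on the quadruple. Therefore $\Theta>1$.

If (T2) failed for all $c$, then up to reflection there would be such quadruples in $K$ with $\limsup\Theta\le1$. Rescale them to diameter $1$. By \eqref{eq:sign}, the distances from $X_1,X_2$ to $X_3,X_4$ are bounded below. Hence $a_{12}a_{34}$ is bounded below too. In the limit we obtain a quadruple in a weak tangent with $\Theta\le1$, which is impossible.
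\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:ell}]
Fix $s$ with $1+k<s<\min(p,2)$. Suppose that $w\in W^{1,s}(Q)$ and $|\bar\partial w|\le k|\partial w|+h$. We can write $\bar\partial w=\mu\partial w+\tilde h$ with $|\mu|\le k$ and $|\tilde h|\le h$. For $\varphi\in C_c^\infty(Q)$, applying (Q3) to $\bar\partial(\varphi w)$ gives
\begin{equation}\label{eq:cacc}
\|D(\varphi w)\|_{L^s}\le C\big(\|\varphi h\|_{L^s}+\|w\,D\varphi\|_{L^s}\big).
\end{equation}

Let $(u_j)$ be as in the definition of sequential rigidity. Then $g_j=\dist(Du_j,K)\to0$ in $L^s$, and we may assume that $u_j\to u$ in $L^s$. By ellipticity, \eqref{eq:cacc} applies to $w=u_j-u_l$ with $h=C(g_j+g_l)$. So $Du_j\to Du$ in $L^s_\loc$, and in $L^1(Q)$ by equi-integrability. In particular $Du\in K$ a.e.

By ellipticity and (Q3), the difference quotients of $u$ in the direction $e_1$ are $k$-quasiregular. By \eqref{eq:cacc} they are bounded in $W^{1,s}_\loc\subset L^2_\loc$. So $\partial_1u$ is quasiregular by (Q2). Its values lie in the closed set $Ke_1$, which has empty interior, so it is constant by (Q1). Since $X\mapsto Xe_1$ is injective on $K$, $Du$ is constant.
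\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:graph}]
Condition (T1) says that neither graph has an induced path on four vertices. So any two points of $M$ are adjacent or have a common neighbor. By reflection, assume that $M=S^-(A)$.

(i) Let $X,X'\in M$ and $Y\in S\setminus M$. The point $Y$ is joined to all of $M$ in the positive graph. If $X$ and $X'$ have a common negative neighbor $Z$, then \eqref{eq:sign} gives $|X-Y|\ge c(|X-Z|+|Y-Z|)$ and $|Y-Z|\ge c|Z-X'|$. Hence $|X-X'|\le c^{-2}|X-Y|$. The same bound follows directly from \eqref{eq:sign} if $X$ and $X'$ are adjacent. Thus $0<\diam M\le2c^{-2}\dist(M,S\setminus M)$. In particular both sets are closed.

(ii) If $Z\in M\setminus\{A\}$ is not adjacent to $A$, and $B$ is a common neighbor, then $c|A-Z|\le|A-B|$ by \eqref{eq:sign}.

(iii) Suppose that both graphs are connected. Let $D=\diam S=|X_0-Y_0|$, and let $F\subset S$ be a finite $(c^2D/4)$-dense subset containing $X_0$ and $Y_0$. Take $X,Y\in F$ with $|X-Y|\ge D/2$. They are adjacent in one graph, and they have a common neighbor $Z\in S$ in the other. By \eqref{eq:sign}, $Z$ is at distance at least $cD/2$ from both. By \eqref{eq:sign} again, a point of $F$ nearest to $Z$ is also a common neighbor. So $X$ and $Y$ are connected within $F$ in both graphs.

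Every point of $F$ is at distance at least $D/2$ from $X_0$ or from $Y_0$. Hence both graphs on $F$ are connected. This contradicts Seinsche's theorem \cite{Se74}: if a finite graph with at least two vertices has no induced path on four vertices, then it or its complement is disconnected.
\end{proof}

\section{Proof of Proposition~\ref{p:tangent}}\label{s:tangent}

We use Lipschitz truncation \cite[Proposition~A.1]{FJM02}. For $u\in W^{1,1}(Q;\R^m)$ and $\lambda>0$ there is a map $u^\lambda$ such that
\begin{equation}\label{eq:trunc}
|Du^\lambda|\le C\lambda,\qquad\lambda|\{u\neq u^\lambda\}|+\int_Q|Du-Du^\lambda|\le C\int_{\{|Du|>\lambda\}}|Du| .
\end{equation}

\noindent\textbf{Step 1.} \emph{A $p$-rigid set $K$ is sequentially $p$-rigid.}
We may assume that $0\in K$. Let $(u_j)$ be as in the definition. Passing to a subsequence, we assume that the distributions of $Du_j$ converge to a probability measure $\nu$. By the bound in $L^{p,\infty}$, the function
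\[
\theta(\lambda)=\lambda^{p-1}\int_{\{|X|\ge\lambda\}}|X|\,d\nu
\]
is bounded. By \eqref{eq:trunc}, $\limsup_j\lambda^p|\{u_j\neq u_j^\lambda\}|\le C\theta(\lambda)$. Now $\dist(Du_j^\lambda,K)$ is at most $C\lambda$, and it tends to $0$ in measure outside $\{u_j\neq u_j^\lambda\}$. So $p$-rigidity and Remark~\ref{r:global} give
\begin{equation}\label{eq:theta}
\limsup_j\int_Q|Du_j^\lambda-(Du_j^\lambda)_Q|^p\le C\theta(\lambda).
\end{equation}
The means $(Du_j^\lambda)_Q$ are bounded independently of $j$ and $\lambda$. Hence
\[
\int\min(|X|,\lambda)^p\,d\nu\le\limsup_j\Big(\int_Q|Du_j^\lambda|^p+\lambda^p|\{u_j\neq u_j^\lambda\}|\Big)\le C
\]
for all $\lambda$. So $\nu$ has a finite $p$-th moment, and $\theta(\lambda)\to0$ as $\lambda\to\infty$. By \eqref{eq:trunc} and \eqref{eq:theta}, the limit superior of $\|Du_j-(Du_j)_Q\|_{L^1}$ is at most $C\theta(\lambda)^{1/p}+C\lambda^{1-p}\theta(\lambda)$. It is therefore zero.

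\medskip
\noindent\textbf{Step 2.} From now on, all members of $\mathcal F$ are sequentially $p$-rigid. For a cube $Q'$ write $\omega(Q')=\fint_{Q'}|Du-(Du)_{Q'}|$. We claim that for each $\eta>0$ there are $s\in(\frac{1+p}2,p)$ and $C_\eta$ such that
\begin{equation}\label{eq:eta}
\omega(Q')\le\eta\,|Q'|^{-1/s}\|Du-(Du)_{Q'}\|_{L^{s,\infty}(Q')}+C_\eta\fint_{Q'}\dist(Du,K)
\end{equation}
for all $K\in\mathcal F$, all cubes $Q'$ and all $u\in W^{1,s}(Q')$.

Suppose not. By the invariances of $\mathcal F$, there are $s_j\uparrow p$, $K_j\in\mathcal F$ and maps $u_j$ on $Q$ such that
\[
(Du_j)_Q=0,\quad\|Du_j\|_{L^{s_j,\infty}}=1,\quad\int_Q|Du_j|\ge\eta,\quad\int_Q\dist(Du_j,K_j)\to0 .
\]
Choose $\lambda_j\to\infty$ with $\lambda_j^{p-s_j}\le2$, and put $v_j=u_j^{\lambda_j}$. By \eqref{eq:trunc}, $Du_j-Dv_j\to0$ in $L^1$. For $1\le t\le C\lambda_j$ we have
\[
|\{|Dv_j|>t\}|\le t^{-s_j}+C\lambda_j^{-s_j}\le Ct^{-p},
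\]
and for larger $t$ this set is null. So $(Dv_j)$ is bounded in $L^{p,\infty}$. Since $\dist(0,K_j)$ is bounded, a subsequence of $(K_j)$ converges to some $K'\in\mathcal F$, and $\dist(Dv_j,K')\to0$ in measure. The sequential rigidity of $K'$ gives $Du_j\to0$ in $L^1$, a contradiction.

\medskip
\noindent\textbf{Step 3.} Let $[Du]_{Q'}^s$ be the supremum of $\sum_i|Q_i|\,\omega(Q_i)^s$ over all families of disjoint subcubes $Q_i\subset Q'$. This quantity is finite if $Du\in L^s$, and it is superadditive over disjoint cubes. John and Nirenberg \cite[Lemma~3]{JN61} proved that
\begin{equation}\label{eq:JN}
\|Du-(Du)_{Q'}\|_{L^{s,\infty}(Q')}\le C_0[Du]_{Q'} .
\end{equation}
The constant $C_0$ can be taken independent of $s\in[\frac{1+p}2,p]$. Indeed, if $F$ is the dyadic maximal function of $Du-(Du)_{Q'}$, the Calder\'on--Zygmund decomposition gives
\[
|\{F>2^{n+1}\lambda\}|\le b\,|\{F>\lambda\}|+(b\lambda)^{-s}[Du]_{Q'}^s\qquad\text{for }\lambda\ge\omega(Q'),\ b>0,
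\]
and one takes $b=2^{-(n+1)p-1}$.

Take $\eta=1/(2C_0)$ in Step~2, and write $g=\dist(Du,K)$. By \eqref{eq:eta}, \eqref{eq:JN} and H\"older's inequality, every cube $Q_i$ satisfies
\[
|Q_i|^{1/s}\omega(Q_i)\le\tfrac12[Du]_{Q_i}+C\|g\|_{L^s(Q_i)} .
\]
Taking the $\ell^s$ norm over a disjoint family in $Q'$, and then the supremum, we find $[Du]_{Q'}\le\frac12[Du]_{Q'}+C\|g\|_{L^s(Q')}$. Hence
\[
\omega(Q')\le C\Big(\fint_{Q'}g^s\Big)^{1/s}\qquad\text{for every cube }Q'\subset Q .
\]
So the sharp maximal function of $Du$ is at most $C(\mathcal M(g^s))^{1/s}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. For $q>s$, the Fefferman--Stein inequality on $Q$ and the maximal theorem give $\|Du-(Du)_Q\|_{L^q}\le C\|g\|_{L^q}$. The constant does not depend on $K\in\mathcal F$, and we conclude by Remark~\ref{r:global}.

For the last assertion, take for $\mathcal F$ the family of weak tangents of $K$. It contains $K$. We saw in the proof of Lemma~\ref{l:nec} that its members are $p$-rigid whenever $K$ is.\qed

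\section{Proof of Proposition~\ref{p:split}}\label{s:split}

Call a splitting \emph{positive} if $\det(X-Y)>0$ on $M\times N$. We first extend (T2) from pairs of points to measures. Then we use this to surround $M$ by loops. Finally we show that gradients cannot cross these loops.

\begin{lemma}\label{l:measures}
Let $(M,N)$ be a positive splitting. Let $\alpha$ and $\beta$ be nonzero nonnegative measures, compactly supported in $M$ and $N$ respectively. Then $\la\alpha+\beta,\alpha\ra>0$ or $\la\alpha+\beta,\beta\ra>0$.
\end{lemma}

\begin{proof}
The form $\la\cdot,\cdot\ra$ depends only on the moments $\hat\mu=\int(1,X,\det X)\,d\mu\in\R^6$. On $\R^6$ it is nondegenerate, of signature $(3,3)$. By Carath\'eodory's theorem we may assume that $\alpha$ and $\beta$ have finite supports, and we replace $M$ and $N$ by these supports. If the conclusion fails, then
\[
b:=\max_{\alpha,\beta}\frac{(-\la\alpha,\alpha\ra)_+(-\la\beta,\beta\ra)_+}{\la\alpha,\beta\ra^2}\ge1,
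\]
where the maximum is over nonzero nonnegative measures on $M$ and $N$.

Replace every point $X$ by $[\theta X^+,X^-]$, with $\theta\ge1$. This does not decrease any $\det(X-Y)$. So it preserves positivity on $M\times N$, and also the inequality in (T2) for negative pairs $\{X_1,X_2\}\subset M$ and $\{X_3,X_4\}\subset N$. These are the only properties we use below. The value $b$ is continuous in $\theta$ and tends to $0$ as $\theta\to\infty$. So we may assume that $b=1$.

Choose a maximizer for which $n_0=\#\supp\alpha+\#\supp\beta$ is minimal. Normalize it so that
\[
\la\alpha,\alpha\ra=\la\beta,\beta\ra=-1,\qquad\la\alpha,\beta\ra=1 .
\]
Let $W$ be the space of sums $\xi+\eta$ of signed measures on $\supp\alpha$ and $\supp\beta$ with $\la\xi,\alpha\ra=\la\eta,\beta\ra=0$. It has dimension $n_0-2$. Put $\alpha_t=\alpha+t\xi$ and $\beta_t=\beta+t\eta$. For small $t$, maximality gives
\[
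\la\alpha_t,\beta_t\ra\ge\sqrt{(1-t^2\la\xi,\xi\ra)(1-t^2\la\eta,\eta\ra)} .
\]
At first order, $W$ is orthogonal to both $\alpha$ and $\beta$. At second order, the form is nonnegative on $W$.

We claim that it is positive definite on $W$. A null vector $\xi+\eta\neq0$ would be orthogonal to all of $W$, and in particular to $\xi$ and $\eta$. Thus $\la\xi,\xi\ra=\la\eta,\eta\ra=-\la\xi,\eta\ra$, and
\[
-\la\alpha_t,\alpha_t\ra=-\la\beta_t,\beta_t\ra=\la\alpha_t,\beta_t\ra\qquad\forall t\in\R .
\]
Move $t$ away from $0$, in a suitable direction, until a weight first vanishes. Both measures remain nonzero, since $\la\alpha_t,\alpha\ra=\la\beta_t,\beta\ra=-1$. We obtain a maximizer with smaller support, which proves the claim.

So the moments map $W$ injectively onto a positive definite subspace of $\R^6$. This subspace is orthogonal to the nonzero null vector $\hat\alpha+\hat\beta$. In signature $(3,3)$ this forces $\dim W\le2$. Neither $\alpha$ nor $\beta$ is supported at one point, so $\alpha=m_1\delta_{X_1}+m_2\delta_{X_2}$ and $\beta=m_3\delta_{X_3}+m_4\delta_{X_4}$, with $2m_1m_2d_{12}=2m_3m_4d_{34}=-1$. By the arithmetic-geometric mean inequality and (T2),
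\[
1=\la\alpha,\beta\ra\ge2\sqrt{m_1m_2m_3m_4}\big(\sqrt{d_{13}d_{24}}+\sqrt{d_{14}d_{23}}\big)\ge\frac1{1-c},
\]
a contradiction.
\end{proof}

A \emph{loop} is a Lipschitz map $\Gamma\colon\R/\Z\to\R^{2\times2}$. If $\det(X-\Gamma(t))>0$ for all $t$, we denote by $\ind_\Gamma X$ the winding number of $\Gamma^+$ around $X^+$.

\begin{lemma}\label{l:loops}
Let $(M,N)$ be a positive splitting with $0\in M$. There are finitely many loops $\Gamma_l$ such that $\det(X-\Gamma_l(t))>0$ for all $X\in M\cup N$ and all $l,t$, and such that $\sum_l\ind_{\Gamma_l}$ equals $1$ on $M$ and $0$ on $N$.
\end{lemma}

\begin{proof}
Let $L$ be large, to be fixed at the end, and let $S=M\cup(N\cap\overline B_L)$. Decompose each probability measure on $S$ as $\mu=\alpha+\beta$, with $\alpha$ on $M$ and $\beta$ on $N$. Define
\[
\mathcal P_M=\{\mu:\alpha\neq0,\ \la\mu,\alpha\ra\le0\},\qquad\mathcal P_N=\{\mu:\beta\neq0,\ \la\mu,\beta\ra\le0\}.
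\]
These sets cover $\{\mu:\la\mu,\mu\ra\le0\}$, and they are disjoint by Lemma~\ref{l:measures}. For $\mu\in\mathcal P_M$ we have, with positive constants independent of $L$,
\[
c'\alpha(M)\int(1+|Y|^2)\,d\beta\le\la\alpha,\beta\ra\le-\la\alpha,\alpha\ra\le C\alpha(M)^2 .
\]
So on $\mathcal P_M$ the mass of $\alpha$ is bounded below, and the second moment of $\mu$ is bounded independently of $L$. In particular $\mathcal P_M$ is weakly-$*$ closed. The same argument, with constants depending on $L$, shows that $\mathcal P_N$ is closed.

For $z\in\C$, identity \eqref{eq:bary} gives
\[
\Phi(z,\mu):=\max_{w\in\C}\int\det(X-[z,w])\,d\mu(X)=\tfrac12\la\mu,\mu\ra+|\bar\mu^+-z|^2 .
\]
The first expression is convex in $\mu$. So $\{\mu:\Phi(z,\mu)\le0\}$ is a connected subset of $\mathcal P_M\cup\mathcal P_N$, and it lies in only one of the two sets. It follows that the compact set
\[
V_M=\{z:\Phi(z,\mu)\le0\text{ for some }\mu\in\mathcal P_M\}
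\]
is disjoint from its analogue $V_N$. Testing with Dirac masses, we see that $X^+\in V_M$ for $X\in M$, and $X^+\in V_N$ for $X\in N\cap\overline B_L$. By the moment bound, $V_M$ lies in an open disc $B_R$ with $R$ independent of $L$.

If $z\notin V_M\cup V_N$, the minimax theorem gives $w$ such that $\det(X-[z,w])>0$ for all $X\in S$. This condition is convex in $w$ and open in $z$. By a partition of unity, we can choose $w=w(z)$ smooth on $\C\setminus(V_M\cup V_N)$.

The compact set $V_M$ lies in the open set $O=B_R\setminus V_N$. So there is a finite family of closed polygonal curves $z_l$ in $O\setminus V_M$ whose total winding number is $1$ on $V_M$ and $0$ outside $O$. The loops $\Gamma_l=[z_l,w(z_l)]$ have the required properties on $S$.

Since $0\in S$, we have $|w(z_l)|<|z_l|<R$. Every $Y\in N$ satisfies $\det Y\ge c|Y|^2$. So if $L$ is large in terms of $R$ and $c$, then $\det(Y-\Gamma_l(t))>0$ and $|Y^+|>R$ for all $Y\in N\setminus\overline B_L$.
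\end{proof}

\begin{lemma}\label{l:degree}
Let $\Gamma$ be a loop and $\gamma>0$. Let $(u_j)$ be bounded in $H^1(B_1;\R^2)$, and let $X_j$ be matrix fields with $\e_j=\|Du_j-X_j\|_{L^2(B_1)}\to0$ and
\[
\det(X_j(x)-\Gamma(t))\ge\gamma(1+|X_j(x)|^2)\qquad\text{for all $t$ and a.e. }x .
\]
Then $|Du_j|^2$ is locally equi-integrable. Along a subsequence, there are integers $n_j$ such that $|\{\ind_\Gamma X_j\neq n_j\}|\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: correction to quasiregular maps.} Put $Y_j^t=X_j-\Gamma(t)$, and on $B_1$ define
\[
\mu_j^t=(Y_j^t)^-/(Y_j^t)^+,\qquad h_j^t=(Du_j-X_j)^--\mu_j^t(Du_j-X_j)^+ .
\]
Extend both by zero. By hypothesis, $|\mu_j^t|\le\kappa<1$ and $|\mu_j^t-\mu_j^{t'}|\le C|t-t'|$, uniformly in $j$. Let $v_j^t$ be the map with zero mean on $B_1$ such that $\bar\partial v_j^t=(I-\mu_j^t\mathcal S)^{-1}h_j^t$ and $\partial v_j^t=\mathcal S\bar\partial v_j^t$. By the resolvent identity,
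\[
\|Dv_j^t\|_{L^2}\le C\e_j,\qquad\|Dv_j^t-Dv_j^{t'}\|_{L^2}\le C\e_j|t-t'| .
\]
Let $G_j=\sup_t|Dv_j^t|$, the supremum being over dyadic rationals $t$. The maximum of the $2^i$ increments at level $i$ has $L^2$ norm at most $C2^{-i/2}\e_j$. Summing over $i$ gives $\|G_j\|_{L^2}\le C\e_j$.

The maps
\[
F_j^t(x)=u_j(x)-\Gamma(t)x-v_j^t(x)
\]
solve $\bar\partial F_j^t=\mu_j^t\partial F_j^t$ in $B_1$, so they are $\kappa$-quasiregular. They are bounded in $H^1$. By (Q2), $|Du_j|^2$ is locally equi-integrable, and $F_j^t(x)$ is continuous in $(t,x)$.

Pass to a subsequence with $u_j\rightharpoonup u$. By (Q2), $F_j^t$ converges to the $\kappa$-quasiregular map $f^t(x)=u(x)-\Gamma(t)x$, locally uniformly in $x$ and uniformly in $t$. Since $DF_j^t-Y_j^t\to0$ in $L^2$, the weak continuity of the Jacobian gives $\det Df^t\ge\gamma$. Hence $\|(Df^t)^{-1}\|\le\Lambda$ a.e., with $\Lambda$ independent of $t$.

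\emph{Step 2: local injectivity.} Suppose that $f^t$ is injective near $x_0$. By (Q1) and the bound just obtained, its inverse is $\Lambda$-Lipschitz on a disc around $f^t(x_0)$. So $|f^t(x)-f^t(y)|\ge|x-y|/\Lambda$ near $x_0$. Therefore $f^{t'}$ is injective near $x_0$ whenever $|\Gamma(t')-\Gamma(t)|<1/\Lambda$. It follows that the discrete set $Z$ where $f^t$ is not locally injective does not depend on $t$.

Fix $x_0\in B_1\setminus Z$ and $t$, and take a closed disc around $x_0$ on which $f^t$ is injective. For $j$ large and $t'$ close to $t$, the map $F_j^{t'}$ has degree $1$ on this disc at all points of a fixed neighborhood of $f^t(x_0)$. As local indices are positive, $F_j^{t'}$ is injective on a fixed smaller disc around $x_0$. By compactness in $t$, there is a disc $D\ni x_0$ on which all the maps $F_j^t$ are injective for $j$ large.

\emph{Step 3: winding numbers.} The set $\{(x,y)\in D^2:x\ne y\}$ is connected. So the winding number $n_j(D)$ of $t\mapsto F_j^t(x)-F_j^t(y)$ around $0$ does not depend on $(x,y)$. By absolute continuity and Lebesgue differentiation on horizontal lines, a.e. $x\in D$ satisfies
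\[
\limsup_{h\to0}\ \sup_t\Big|\frac{F_j^t(x+he_1)-F_j^t(x)}h-Y_j^t(x)e_1\Big|\le G_j(x)+|Du_j(x)-X_j(x)| .
\]
Here we first take the supremum over dyadic $t$, and then use continuity in $t$. The right-hand side tends to $0$ in measure, while $|Y_j^te_1|$ is bounded below uniformly. So outside a set of vanishing measure, $n_j(D)$ is the winding number of $t\mapsto Y_j^te_1=(Y_j^t)^++(Y_j^t)^-$. Since $|(Y_j^t)^-|<|(Y_j^t)^+|$, this is $\ind_\Gamma X_j$.

Consequently, the numbers $n_j(D)$ of two overlapping discs agree for large $j$. The set $B_1\setminus Z$ is connected and has full measure, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:split} completed]
After a reflection and passing to a subsequence, the splittings are positive and converge to a positive splitting $(M,N)$ with $0\in M$. Take the loops $\Gamma_l$ of Lemma~\ref{l:loops}.

For large $j$, the total index is $1$ on $M_j$ and $0$ on $N_j$, and $\det(X-\Gamma_l(t))\ge\gamma(1+|X|^2)$ on $M_j\cup N_j$ for some $\gamma>0$. Inside a large fixed ball this follows from the convergence of the sets. Outside it, it follows from the bound $\det X\ge c|X|^2$ on $N_j$.

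Let $X_j(x)$ be a measurable choice of a point of $M_j\cup N_j$ nearest to $Du_j(x)$. Apply Lemma~\ref{l:degree} to each loop. Along a subsequence, outside a set of vanishing measure, either $X_j\in M_j$ everywhere or $X_j\in N_j$ everywhere. The local equi-integrability of $|Du_j|^2$ upgrades this to the stated convergence.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:ell}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:ell}]
The $k$-elliptic closed sets satisfying (P) with a given $c$ form a family which is stable under translations, dilations and limits. So (i) follows from Lemma~\ref{l:ell}, Proposition~\ref{p:tangent} and Remark~\ref{r:global}.

In (ii), necessity is given by Lemma~\ref{l:nec}. On a connected set without rank-one connections, $\det(X-Y)$ does not change sign \cite[Lemma~1]{Sv93}. So a connected set satisfying (R) is elliptic up to reflection, and (i) applies with $p=2$.
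\end{proof}

We turn to Theorem~\ref{t:main}. Necessity is Lemma~\ref{l:nec}. The closed sets satisfying the four conditions with a given $c$ form a family which is stable under translations, dilations and limits. By Proposition~\ref{p:tangent}, it suffices to find $p=p(c)$ such that each of them is sequentially $p$-rigid.

\medskip
\noindent\textbf{Step 1.} \emph{There is $C_1=C_1(c)\ge2$ such that, for every splitting $(M,N)$ and every $u\in H^1(B_1;\R^2)$,}
\begin{equation}\label{eq:peel}
\int_{B_\rho}\dist^2(Du,M)\le C_1\int_{B_{\rho'}}\dist^2(Du,M\cup N)
\end{equation}
\emph{whenever} $\rho+4\|\dist(Du,M)\|_{L^2(B_1)}/\dist(M,N)\le\rho'\le1$.

We use a covering argument in the spirit of \cite{DS06}. Normalize so that $0\in M$ and $\dist(M,N)=1$. Let $h=\dist(Du,M)$, extended by zero outside $B_1$, and let $g=\dist(Du,M\cup N)$. There is $\delta=\delta(c)>0$ such that, for every disc $D$ with $2D\subset B_1$,
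\begin{equation}\label{eq:local}
\fint_Dh^2=\tfrac14\quad\text{and}\quad\fint_{2D}h^2\le\tfrac14\qquad\Longrightarrow\qquad\fint_{2D}g^2\ge\delta .
\end{equation}
Otherwise we could rescale a sequence of counterexamples so that $2D=B_1$ and apply Proposition~\ref{p:split}. The first alternative gives $\fint_Dh_j^2\to0$, and the second gives $\liminf\fint_Dh_j^2\ge1$. Both are impossible.

On $\{h\le1/2\}$ we have $h=g$. For a Lebesgue point $x\in B_\rho$ of $h^2$ with $h(x)>1/2$, let $r(x)$ be the largest radius with $\fint_{B_r(x)}h^2\ge1/4$. Equality holds at this radius, and $r(x)\le2\|h\|_{L^2}$. So $B_{2r(x)}(x)\subset B_{\rho'}$, and \eqref{eq:local} applies to $D=B_{r(x)}(x)$. By Vitali's lemma, we can select such discs $D_i$ so that the discs $2D_i$ are disjoint and the discs $10D_i$ cover all these points. Then
\[
\int_{B_\rho\cap\{h>1/2\}}h^2\le\sum_i\tfrac14|10D_i|\le\frac{25}{4\delta}\int_{B_{\rho'}}g^2,
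\]
which proves \eqref{eq:peel}.

\medskip
\noindent\textbf{Step 2.} \emph{Choice of $p$ and reduction to a statement on signs.}
Let $n_1-1$ be the largest cardinality of a $c_1$-separated subset of the ball of radius $2$ in $\R^{2\times2}$. Put $a=n_1\log_2C_1$, and fix $p>2+a$.

Let $K$ satisfy the four conditions, and let $(u_j)$ be as in the definition of sequential $p$-rigidity. Passing to a subsequence, we assume that $(Du_j)$ generates a Young measure $(\nu_x)$. Fix a disc contained in $Q$ and rescale it to $B_1$. Let $S\subset K$ be the support of $\int_{B_{1/2}}\nu_x\,dx$. Since $p>2$, we have $\dist(Du_j,K)\to0$ in $L^2(B_1)$ and $\dist(Du_j,S)\to0$ in $L^2(B_{1/2})$.

We claim that $\det(X-Y)$ does not change sign on $S$. Granting this, $S$ is elliptic up to reflection, and $Se_1$ has empty interior. By Lemma~\ref{l:ell}, $\nu_x$ is a constant Dirac mass on every square contained in $B_{1/2}$. As the disc was arbitrary and $Q$ is connected, $Du_j$ converges to a constant in measure. It then converges in $L^1(Q)$, as required.

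Suppose that the claim is false. Then some point of $S$ has neighbors in both graphs on $S$. Indeed, if each point saw only one sign, any two points would see the same one. By translation, we assume that this point is $0$.

\medskip
\noindent\textbf{Step 3.} \emph{The set $S$ is bounded.}
Suppose first that one of the two sets $\{X\in K:\pm\det X>0\}$ is bounded. The corresponding component $M=K^\pm(0)$ is different from $\{0\}$, and it is bounded by Lemma~\ref{l:graph}(ii). If $M=K$ we are done. Otherwise $(M,K\setminus M)$ is a splitting. Proposition~\ref{p:split}, after a dilation, gives $S\subset M$ or $S\subset K\setminus M$. Since $0\in S$, the first inclusion holds.

Suppose now that both sets are unbounded. Put
\[
E=\sup_j\|Du_j\|_{L^2(B_1)},\qquad\lambda_0=1+16n_1E/c_1 .
\]
Pick $A^\pm\in K$ with $\pm\det A^\pm>0$ and $|A^\pm|\ge\lambda_0$, and let $\lambda=\max(|A^+|,|A^-|)/c_1$. For $R>\lambda$ we construct compact sets
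\[
K\cap\overline B_R=M_0\supset M_1\supset\dots\supset M_J\ni0 .
\]
Write $D_i=\diam M_i$. We stop as soon as $D_i\le\lambda$. If $D_i>\lambda$, we let $M_{i+1}$ be one of the components $M_i^\pm(0)$ which differs from $M_i$. It exists by Lemma~\ref{l:graph}(iii).

We check by induction that each $(M_i,M_{i-1}\setminus M_i)$ is a splitting, and that
\begin{equation}\label{eq:gap}
r_i:=\dist(M_i,M_{i-1}\setminus M_i)\ge c_1D_i,\qquad D_i\ge\lambda_0 .
\end{equation}
Assume this up to the index $i$, and let $D_i>\lambda$. Every point of $K\setminus M_i$ lies outside $\overline B_R$ or was removed at an earlier step. So it has norm at least $c_1D_i>|A^\pm|$, and therefore $A^+,A^-\in M_i$. Hence $M_{i+1}$ contains $A^+$ or $A^-$. Thus $D_{i+1}\ge\lambda_0$, and Lemma~\ref{l:graph}(i) gives the rest.

Next we count the steps. Choose $Y_i\in M_{i-1}\setminus M_i$. For $l>i$ we have $Y_l\in M_i$, so $|Y_l|\le D_i$ and $|Y_l-Y_i|\ge c_1D_i$. Hence, for any $t>0$, at most $n_1$ indices $i\ge1$ satisfy $D_i\in[t,2t)$. Since $\lambda_0\le D_i\le2R$, the construction stops, and
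\[
J\le n_1\log_2(4R),\qquad\sum_{i=1}^J\frac{4E}{r_i}\le\frac{8n_1E}{c_1\lambda_0}\le\frac12 .
\]
As $0\in M_i$, we have $\|\dist(Du_j,M_i)\|_{L^2(B_1)}\le E$. So we can apply \eqref{eq:peel} $J$ times, starting from the radius $1/2$, without leaving $B_1$. Since $M_J\subset\overline B_\lambda$, we obtain
\[
\int_{B_{1/2}}\dist^2(Du_j,\overline B_\lambda)\le C_1^J\int_{B_1}\dist^2(Du_j,M_0),\qquad C_1^J\le(4R)^a .
\]
We have $\dist(X,M_0)=\dist(X,K)$ if $|X|\le R/2$, and $\dist(X,M_0)\le|X|$ for all $X$. The bound in $L^{p,\infty}$ therefore gives
\[
\limsup_j\int_{B_{1/2}}\dist^2(Du_j,\overline B_\lambda)\le(4R)^a\sup_j\int_{\{|Du_j|>R/2\}}|Du_j|^2\le CR^{a+2-p}.
\]
Neither $\lambda$ nor $C$ depends on $R$. Letting $R\to\infty$, we conclude that $S\subset\overline B_\lambda$.

\medskip
\noindent\textbf{Step 4.} \emph{Conclusion.}
The set $S$ is compact, and $0$ has neighbors in both graphs on $S$. By Lemma~\ref{l:graph}(i) and (iii), there is a splitting $(M,N)$ with $0\in M$ and $M\cup N=S$. Apply Proposition~\ref{p:split} in $B_{1/2}$. The measure $\int_{B_{1/2}}\nu_x\,dx$ is then supported in $M$ or in $N$. This contradicts the definition of $S$, and proves the claim of Step~2.\qed

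\section{Two counter-examples}\label{s:ex}

We now show that the restrictions on $p$ in the two theorems are needed.

\begin{proposition}\label{p:ex}
\begin{itemize}
\item[(i)] For each $k\in(0,1)$ there is a $k$-elliptic curve $K$, made of two segments, with $p_K=1+k$.
\item[(ii)] For each $R>1$ there is a countable compact set $K$ with
\[
1+\frac{\log\frac{R+1}{R-1}}{\log R}\le p_K<\infty .
\]
\end{itemize}
\end{proposition}

The lower bound in (ii) tends to infinity as $R\to1$. For $R=2$ it equals $\log_26>2$. That set satisfies the $L^p$ estimate for all large $p$, but not the $L^2$ estimate.

\begin{proof}
Both sets consist of diagonal matrices, and we write $(x,y)$ for $\operatorname{diag}(x,y)$. Condition (P) holds because $Ke_1$ lies in a line.

In each case we construct a weak tangent $K'$ and laminates of finite order $\nu_n$ with three properties: $\nu_n(|X|>t)\le Ct^{-p}$ for all $t$, $\nu_n(\R^{2\times2}\setminus K')\to0$, and the limit of $\nu_n$ is not a Dirac mass. Each $\nu_n$ is generated by a sequence of gradients bounded by $C\max_{\supp\nu_n}|X|$. A diagonal sequence then shows that $K'$ is not sequentially $p$-rigid. By Proposition~\ref{p:tangent}, $p_K\ge p$.

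(i) Let $\sigma=(1-k)/(1+k)$ and
\[
K=\{(\sigma t,t):0\le t\le1\}\cup\{(-t,-\sigma t):0\le t\le1\}.
\]
All chords have slope in $[\sigma,1/\sigma]$. So $K$ is $k$-elliptic, and $p_K\le1+k$ by Theorem~\ref{t:ell}. Let $K'$ be the weak tangent consisting of the two half-lines.

We use a staircase laminate of the kind studied in \cite{AFS08}. Split $P_n=(-n,n)$ into $(\sigma n,n)\in K'$ and $(-n-1,n)$. Then split the latter into $(-n-1,-\sigma(n+1))\in K'$ and $P_{n+1}$. The weights given to the two points of $K'$ in these splittings are
\[
\frac1{(1+\sigma)n+1}\quad\text{and}\quad\frac1{(1+\sigma)(n+1)},
\]
and both equal $\frac{1+k}{2n}+O(n^{-2})$. Starting from $P_1$, the mass which reaches $P_n$ is therefore comparable to $n^{-(1+k)}$. This gives the required laminates with $p=1+k$.

(ii) Let $T(x,y)=R\,(-y,x)$ and $A_n=T^n(1,1)$ for $n\in\Z$. Set
\[
K=\{0\}\cup\{A_n:n\le0\}.
\]
Suppose that $X=0$, or that $X=A_m$ with $m<n$. Then the two diagonal entries of $A_n-X$ have the same signs as those of $A_n$, and their moduli lie between $R^n-R^{n-1}$ and $2R^n$. This gives (R). It also shows that, in any quadruple, the point of largest norm sees the other three with the same sign. In the sign patterns of (T1) and (T2), every point sees both signs. So these patterns never occur, and $p_K<\infty$ by Theorem~\ref{t:main}.

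The sets $R^{4j}K$ converge to $K'=\{0\}\cup\{A_n:n\in\Z\}$. Let $P_n=T^n(1/R,1)$. Since $P_1=(-R,1)$, the matrix $A_n-P_{n+1}$ has rank one, and
\[
P_n=(1-\theta)A_n+\theta P_{n+1},\qquad\theta=\frac{R-1}{R(R+1)} .
\]
Starting from $P_0$, the mass which reaches $P_n$ is $\theta^n$, while $|P_n|$ and $|A_n|$ are comparable to $R^n$. This gives the required laminates with $R^{-p}=\theta$, which is the stated lower bound.
\end{proof}

\end{document}
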